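# Transcendence and algebraic independence of Goss L-values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the special L-value of every nonzero abelian Anderson module is transcendental, for every coefficient ring, global base field and Artin twist. We then prove a general algebraic independence theorem for non-critical L-values. It determines all algebraic relations among the Artin–Goss L-values of an arbitrary global function field at positive integers. At finite places we prove the Caruso–Gazda conjecture on orders of vanishing for abelian Anderson modules, together with an exact non-vanishing criterion.

## 1. Introduction

Let $X$ be a smooth projective geometrically connected curve over $\mathbb F_q$, of characteristic $p$, with function field $K$. Fix a place $\infty$, and let $A$ be the ring of functions regular outside $\infty$. Put $k=\overline K$ and fix an embedding $k\subset\mathbb C_v$ for each place $v$. Transcendence and algebraic independence are over $k$ unless another field is named. We write $x\sim y$ if $x=cy$ with $c\in k^\times$.

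Fix a uniformizer $\pi\in K$ at $\infty$ and the sign function with $\operatorname{sgn}\pi=1$. Let $I\mapsto[I]\in k^\times$ be Goss's exponentiation of ideals [Go, §8.2], a homomorphism with $[aA]=a/\operatorname{sgn}a$. Artin representations have coefficients in $\overline{\mathbb F}_q$, and their images may have order divisible by $p$. Put
$$L(\rho,n)=\prod_{\mathfrak p}\det\big(1-[\mathfrak p]^{-n}\rho(\mathrm{Frob}_{\mathfrak p})\big)^{-1}\quad(n\ge1),\qquad \zeta_A(n)=L(\mathbf 1,n).$$
For an abelian Anderson $A$-module $E$ over a finite extension $F/K$, an Artin representation $\rho$ of $G_F$, and $n\geq0$, put
$$L(E^\vee,\rho,n)=\prod_{\mathfrak P}\det\big(1-[N_{F/K}\mathfrak P]^{-n}\,\mathrm{Frob}_{\mathfrak P}\mid V_\lambda(E)^\vee\otimes\rho\big)^{-1}.$$
We omit finitely many bad factors, which changes these values only up to $\sim$. In particular $L(E^\vee,\mathbf 1,0)$ is Taelman's L-value [Ta] up to $\sim$.

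### Previous results

For $A=\mathbb F_q[\theta]$, Yu [Yu] proved that $\zeta_A(n)$ is transcendental, and Chang and Yu [CY] found all relations among these numbers. Goss asked for an extension to general $A$; Green and Ngo Dac [GND] treated elliptic curves. Lutes and Papanikolas [LP] treated Dirichlet characters of prime modulus at $n=1$, for rings of class number one.

For Drinfeld modules over $\mathbb F_q(\theta)$, transcendence results are due to Chang, El-Guindy and Papanikolas [CEP] and to Gezmiş and Namoijam [GN]. Ye [Ye] proved that $L(\varphi^\vee,\rho,0)$ is transcendental. This was extended to non-negative integers in [Tw], which also gives the transcendence of $L(\rho,n)$ in that setting. Transcendence for general Anderson modules is a problem of Anglès, Ngo Dac and Tavares Ribeiro [ANT, Problem 4.1].

At finite places, non-vanishing is known for Carlitz zeta values [Yu] and for certain Dirichlet values at $1$ [AT]. See [Pl] for algebraic independence of $v$-adic Carlitz multiple polylogarithms. Caruso and Gazda [CG] conjectured that the order at $T=1$ of the $v$-adic L-series of a $t$-motive, with its Euler factor at $v$ restored, does not depend on $v$.

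### New results

**Theorem A.** *For all $A$, $F$, $E\ne0$, $\rho\neq0$ and $n\ge0$, the value $L(E^\vee,\rho,n)$ is transcendental.*

No purity or uniformizability is assumed.

Let $G_\infty=\mathrm{Gal}(K_\infty^{\rm sep}/K_\infty)$ and $Q=q^{\deg\infty}$. Choose $\eta$ with $\eta^{Q-1}=-1/\pi$, and put $\varepsilon(g)=g(\eta)/\eta$ for $g\in G_\infty$. Call $(\rho,n)$ *critical* if $\rho(g)=\varepsilon(g)^n\,\mathrm{Id}$ for all $g\in G_\infty$. Put $\varpi=\zeta_A(Q-1)^{1/(Q-1)}$. For $A=\mathbb F_q[\theta]$ this is the Carlitz period up to $\sim$.

**Theorem B.** *Let $A$ be arbitrary.*

1. *If $(\rho,n)$ is critical, then $L(\rho,n)\sim\varpi^{n\dim\rho}$.*
2. *The number $\varpi$ and the values $L(\rho,n)$ are algebraically independent, where $\rho$ runs over the irreducible Artin representations of $G_K$ up to isomorphism, $p\nmid n$, and $(\rho,n)$ is not critical.*

The value $L(\rho,n)$ is multiplicative in exact sequences. Also $L(\rho,n)^p=L(\rho^{(p)},pn)$, where $\rho^{(p)}$ is obtained by raising matrix entries to the $p$-th power. So Theorem B determines all algebraic relations among all the $L(\rho,n)$. The case $\rho=\mathbf 1$ solves Goss's problem for every curve. Part 1 extends classical results of Carlitz and Goss.

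**Theorem C.** *Let $A=\mathbb F_q[\theta]$. Let $\varphi$ run over a set of Drinfeld modules over $K$ of rank at least $2$, with $\mathrm{End}_k(\varphi)=A$ and pairwise non-isogenous over $k$. Let $\rho$ run over the irreducible Artin representations up to isomorphism, and let $n\ge0$. When $n=0$, require*
$$\dim_k\mathrm{Hom}_{G_\infty}(\rho,\Lambda_\varphi\otimes_Ak)<\dim\rho,$$
*where $\Lambda_\varphi$ is the period lattice. Then the values $L(\varphi^\vee,\rho,n)$, together with the numbers in Theorem B(2), are algebraically independent.*

**Theorem D.** *Let $A$ be arbitrary and let $v$ denote a finite place.*

1. *For an abelian Anderson module $E$, the order at $T=1$ of the $v$-adic L-series of $E^\vee$ is independent of $v$.*
2. *For irreducible $\rho$ and $n\geq1$, the $v$-adic value $L_v(\rho,n)$ is nonzero if and only if $\mathrm{Hom}_{G_\infty}(\rho,\varepsilon^n)=0$. For fixed $v$, the nonzero values with $p\nmid n$ are algebraically independent.*

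These results follow from three general theorems stated in §2. We do not determine the relations among the critical values of arbitrary motives, nor prove the Caruso–Gazda conjecture for arbitrary $t$-motives.

### Method

A class formula expresses each L-value as a determinant in values of Mahler functions (§3). The idea of applying Mahler's method to function field periods is due to Denis. Our only Diophantine input is Fernandes's analogue of Nishioka's theorem.

The main new step (§4) follows the variety of algebraic relations along the Frobenius orbit and through the singular point of the Mahler equation. This produces a specialization at which the determinant vanishes, so the determinant cannot be a nonzero algebraic number. Algebraic independence then comes from a Galois group computation in the style of Ribet, Bertrand, Hardouin and Chang–Yu (§5).

## 2. Motives and the general theorems

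Let $\mathcal K$ be the fraction field of $K\otimes_{\mathbb F_q}k$, and let $\sigma(a\otimes c)=a^q\otimes c$. Then $\sigma$ is pullback by a $k$-morphism $\mathrm{Fr}:X_k\to X_k$, which is bijective on points. We have $\mathcal K^\sigma=k$ and
$$\operatorname{ord}_P(\sigma g)=q\operatorname{ord}_{\mathrm{Fr}P}(g).\tag{1}$$
The points of $X(\overline{\mathbb F}_q)$ are periodic under $\mathrm{Fr}$, and all other orbits are infinite. Let $\xi\in X(k)$ be the point given by $K\subset k$, and put $\xi_i=\mathrm{Fr}^i\xi$ for $i\in\mathbb Z$.

A *$\tau$-module* is a finite-dimensional $\mathcal K$-space with a $\sigma$-semilinear map $\tau$ whose image spans it. In a basis, $\tau=B\sigma$ with $B$ invertible.

Let $S\ni\infty$ be a finite set of places, $R$ the ring of $S$-integers, and $R_k=R\otimes_{\mathbb F_q} k$. A *motive* is a finitely generated projective $R_k$-module $N$ with a $\tau$-module structure on $N_{\mathcal K}$, such that $\sigma^*N\dashrightarrow N$ is an isomorphism at every point of $\operatorname{Spec}R_k$ except possibly $\xi$. The main example is the dual of the motive of an abelian Anderson module (§7). Define
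$$L(N,T)=\prod_{\mathfrak p\notin S}\det{}_k(1-T\tau\mid N/\mathfrak pN)^{-1}\in k[[T]].$$
For $v\in S$ this is an entire function $L_v(N,T)$ on $\mathbb C_v$ (Proposition 3.1). Put $L_v(N)=L_v(N,1)$.

We use the following terms.

- $N$ is *positive* if $N\subsetneq R_k\,\tau N$.
- $N$ is *convergent* if all eigenvalues of $\tau$ on all $N/\mathfrak pN$ satisfy $|\cdot|_\infty<1$. Then all nonconstant coefficients of $L(N,T)$ satisfy $|\cdot|_\infty<1$, so $L_\infty(N)\ne0$. Enlarging $S$ multiplies $L(N,T)$ by a polynomial over $k$ that is nonzero at $1$.
- $N$ is *simple* if $N_{\mathcal K}$ is a simple $\tau$-module. If $W\subset N_{\mathcal K}$ is $\tau$-stable, then $N\cap W$ and $N/(N\cap W)$ are motives. So $L(N,T)$ is the product of the L-series of the simple constituents.
- $N^{(p)}$ is the pullback of $N$ by the absolute Frobenius; the entries of $B$ are raised to the $p$-th power. Thus $L_v(N^{(p)})=L_v(N)^p$. Two motives are *equivalent* if one is isomorphic to the $p^e$-twist of the other for some $e\ge0$.

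Put $N'=N+R_k\tau N$, $\mathfrak t=N'/N$ and $d=\dim_k\mathfrak t$. The module $\mathfrak t$ is supported at $\xi$, whose maximal ideal we call $\mathfrak m$.

Take $m\ge1$ with $\mathfrak m^{q^m}\mathfrak t=0$. The map $\tau^m$ sends the stalk $N_{\xi_m}$ into $N'_\xi$. By (1), it induces a $k$-linear map on the fibre,
$$\jmath:N|_{\xi_m}\longrightarrow\mathfrak t.$$
Its image is independent of $m$ and generates $\mathfrak t$ as a module. Its rank $h(N)$ therefore satisfies
$$\dim\mathfrak t/\mathfrak m\mathfrak t\le h(N)\le\min(d,\operatorname{rk}N).\tag{2}$$

**Lemma 2.1.** *If $g\in N_{\mathcal K}$ and $(1-\tau)g\in N'$, then $g\in N$.*

*Proof.* For $P\ne\xi$, the pole order of $g$ at $P$ is $q$ times its pole order at $\mathrm{Fr}P$. This excludes poles at periodic points. A pole at $\xi_i$ with $i\le0$ would propagate backwards forever. A pole at any other point would propagate forwards forever. ∎

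Applied to Hom motives, the lemma shows that morphisms of $\tau$-modules preserve the lattices $N$. It also shows that a convergent motive has no nonzero $\tau$-invariant in $N_{\mathcal K}$, since such an element would give the eigenvalue $1$ on some $N/\mathfrak pN$.

For $v\in S$ choose a uniformizer $\pi_v\in K$. Put
$$\widehat{\mathcal K}_v=\prod_{x\mid v}k((\pi_v)),\qquad\widehat N_v=N\otimes\widehat{\mathcal K}_v,\qquad\Lambda_v(N)=\{f\in\widehat N_v:\tau f=f\},$$
where $x$ runs over the points of $X(k)$ above $v$. The function $\pi_v$ identifies the residue disc $D_x\subset X(\mathbb C_v)$ with the open unit disc. Frobenius permutes these discs cyclically, and their union contains every $\xi_i$.

**Lemma 2.2.** *Let $f\in\widehat N_v$ with $b=(1-\tau)f\in N_{\mathcal K}$. The components $f^x$ have coefficients in a finite extension of $K$ and extend to meromorphic sections on $D_x$. If $b\in N'$, then $f$ is holomorphic at $\xi_i$ for all $i\ge1$, and the field $k(f(\xi_i))$ does not depend on $i\ge1$.*

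*Proof.* Subtracting an element of $N_{\mathcal K}$, we may assume that $f$ and $b$ vanish to high order $l$ at each $x$. Then $f=\sum_{i\geq0}\tau^ib$, which gives the claim about coefficients. For $g$ vanishing to order $l$, the Gauss norms at radius $\gamma<1$ satisfy $\|\sigma g\|_\gamma\le\gamma^{(q-1)l}\|g\|_\gamma$. So the series converges for large $l$ and small $\gamma$.

The equation $f=b+B\sigma f$ continues $f$ from radius $\gamma$ to radius $\gamma^{1/q}$, and hence to the whole disc. The original $f$ is holomorphic at $\xi_i$ for large $i$. When $b\in N'$, the equation transfers this to all $i\ge1$, and it relates $f(\xi_i)$ to $f(\xi_{i+1})$ by an invertible affine map over $k$. ∎

The same proof works for any $\tau$-module and any rational $b$, provided $i$ is large.

The *period field* $\mathcal P_v$ is generated over $k$ by the coordinates of all $\omega(\xi_1)$, for $\omega\in\Lambda_v(N)$ and $N$ simple. Call $N$ *critical at $v$* if $\dim\Lambda_v(N)=h(N)$.

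**Theorem 1.** *If $N$ is positive, $v\in S$ and $c\in k^\times$, then $L_v(N,c)$ is zero or transcendental.*

**Theorem 2.** *Fix $v\in S$. Let $N_1,\dots,N_s$ be pairwise inequivalent simple convergent motives with $L_v(N_i)\ne0$. If $N_i$ is critical at $v$, then $L_v(N_i)\in\mathcal P_v$. The values $L_v(N_i)$ of the remaining $N_i$ are algebraically independent over $\mathcal P_v$.*

**Theorem 3.** *Let $N$ be convergent. Then $\operatorname{ord}_{T=1}L_v(N,T)$ is the same for all $v\in S\setminus\{\infty\}$. It is positive if and only if $\Lambda_\infty(N_0)\ne0$ for some simple constituent $N_0$ of $N$.*

## 3. A class formula

Put $\widehat N=\prod_{v\in S}\widehat N_v$, and define the space of *units*
$$U=\{f\in\widehat N:(1-\tau)f\in N'\}/N.$$
Let $\mathrm{reg}_v(f)$ be the polar part at $\xi$ of the component $f_v$. Put $b=(1-\tau)f$. From $f=b+\tau b+\dots+\tau^{m-1}b+\tau^mf$ we get, for large $m$,
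$$\mathrm{reg}_v(f)=[b+\tau b+\dots+\tau^{m-1}b]+\jmath\big(f_v(\xi_m)\big)\ \in\ \mathfrak t\otimes\mathbb C_v.\tag{3}$$
The first term lies in $\mathfrak t$ and does not depend on $v$.

Part (a) below is in the line of Taguchi–Wan [TW]. Parts (b) and (c) are variants of the class formulas of V. Lafforgue [La], Taelman [Ta] and Caruso–Gazda–Lucas [CGL]. We prove the form that we need.

**Proposition 3.1.** *Let $v\in S$.*

*(a) $L(N,T)$ is entire on $\mathbb C_v$.*

*(b) We have $d\le\dim U<\infty$. If $\dim U>d$, then $L_v(N)=0$. If $\dim U=d$, then $L_v(N)\sim\det(\mathrm{reg}_v)$, computed in $k$-bases of $U$ and $\mathfrak t$.*

*(c) There are $0\neq\Delta\in k[T]$ and $u_1,\dots,u_d\in\widehat N[[T-1]]$, independent of $v$, such that $(1-T\tau)u_i\in N'[[T-1]]$ and*
$$\Delta(T)^{d-1}L_v(N,T)=\det(\mathrm{reg}_vu_1,\dots,\mathrm{reg}_vu_d).$$
*Here $\mathrm{reg}_v$ takes the polar part at $\xi$ coefficientwise.*

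*Proof.* We use Serre's Fredholm theory [Se]. For a completely continuous operator $\kappa$, the series $\det(1-T\kappa)$ is entire, is computed from principal minors, and depends continuously on $\kappa$. Determinants are multiplicative and vanish exactly at non-invertible operators. The resolvent $\det(1-T\kappa)(1-T\kappa)^{-1}$ is entire.

*Reduction to the line.* Choose $z\in K$ whose set of poles is $S$, and put $\alpha=z(\xi)$, so that $|\alpha|_v>1$. As a $k[z]$-module, $N=k[z]^r$ for some $r$. Then $\widehat N=k((1/z))^r$, and $\tau=B\sigma$ for a matrix $B$ over $k[z,(z-\alpha)^{-1}]$.

The Euler product may be taken over the primes $\ell$ of $\mathbb F_q[z]$. Indeed, $\tau$ is nilpotent on the kernel of $N/\ell N\to\bigoplus_{\mathfrak p\mid\ell}N/\mathfrak pN$.

Identify $\widehat N/N$ with $\mathcal H=z^{-1}k[[1/z]]^r$, and put $\mathcal H^l=z^{-l}k[[1/z]]^r$. Identify $\mathfrak t$ with a space of polar parts at $\alpha$, so that $\mathfrak t\subset\mathcal H$.

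Fix $\gamma\in|\mathbb C_v^\times|$ with $|\alpha|<\gamma<|\alpha|^q$. Let $\mathcal H_\gamma$ be the Banach space of vectors of functions holomorphic on $|z|\ge\gamma$ and vanishing at infinity. For $f\in\mathcal H_\gamma$, the function $\sigma f$ is holomorphic on $|z|\ge\gamma^{1/q}$. So $\tau f$ has a polar part $\mathrm{pp}(\tau f)\in\mathfrak t\otimes\mathbb C_v$ at $\alpha$. Define
$$\kappa_0f=\tau f-(\text{its polynomial part at infinity}),\qquad\kappa f=\kappa_0f-\mathrm{pp}(\tau f).$$
Both operators are completely continuous, because $\sigma$ is and $\kappa-\kappa_0$ is continuous of finite rank.

*(a)* We claim that
$$L(N,T)=\det(1-T\kappa).\tag{4}$$
Write $B=\sum B_jz^j$ near $0$. By partial fractions, $\kappa(z^{-i}e)$ is the polar part at $0$ of $Bz^{-qi}e$. So $\kappa$ has the block matrix $(B_{qi-j})_{j,i\ge1}$. This matrix also defines a completely continuous operator on $\mathcal H_{\gamma'}$ for $1<\gamma'<|\alpha|$, with the same determinant. Truncating $B$ and passing to the limit on that space, we may assume that $B$ is a polynomial matrix.

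Now we use Dwork's argument. Lift $B$ to the Witt vectors of $\mathbb C_v$, and lift the Euler product using Teichmüller points. Write
$$\operatorname{tr}\big(B(z)B(z^q)\cdots B(z^{q^{j-1}})\big)=\sum_i c_iz^i.$$
Then $\operatorname{tr}\kappa^j=\sum_{i\ge1}c_{i(q^j-1)}$. The sum of the displayed polynomial over the roots of $z^{q^j}=z$ is $(q^j-1)\operatorname{tr}\kappa^j+q^j\operatorname{tr}B(0)^j$. Hence the lifted Euler product equals
$$\frac{\det(1-T\kappa)}{\det(1-qT\kappa)\det(1-qTB(0))}.$$
Reduction modulo $p$ gives (4), and (a) follows.

*(b)* The operator $\kappa_0$ also acts on $\mathcal H$, and $\kappa_0\mathcal H^l\subset\mathcal H^{l+1}$ for all large $l$. So its Fredholm determinant is the polynomial
$$\Delta(T)=\det(1-T\kappa_0\mid\mathcal H/\mathcal H^l)\in k[T].$$
Moreover $1-\kappa_0$ is bijective on $\mathcal H^l$ and on the corresponding subspace of $\mathcal H_\gamma$.

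The space $U$ is the kernel of $1-\kappa_0:\mathcal H\to\mathcal H/\mathfrak t$. By the previous paragraph this map has index $d$, and $U\subset\mathcal H_\gamma$. For $f\in U$ we have
$$(1-\kappa)f=(1-\kappa_0)f+\mathrm{pp}(\tau f)=\mathrm{pp}(f)=\mathrm{reg}_v(f).$$
If $\dim U>d$, then $1-\kappa$ has a kernel on $U\otimes\mathbb C_v$, so $L_v(N)=0$.

If $\dim U=d$, then $1-\kappa_0:\mathcal H\to\mathcal H/\mathfrak t$ is onto. Take $l$ large with $U\cap\mathcal H^l=0$. Choose a linear map $\beta:\mathcal H/\mathcal H^l\to\mathfrak t$ such that, with $\kappa_1=\kappa_0+\beta$, the operator $1-\kappa_1$ maps $U$ isomorphically onto $\mathfrak t$. Then $1-\kappa_1$ is bijective on $\mathcal H$ and on $\mathcal H^l$, so $\det(1-\kappa_1)\in k^\times$.

The operator $(1-\kappa)(1-\kappa_1)^{-1}$ differs from the identity by a map into $\mathfrak t\otimes\mathbb C_v$. Its determinant is therefore that of its restriction to this space, which is $\mathrm{reg}_v\circ(1-\kappa_1)^{-1}$. This proves (b).

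*(c)* For a basis $e_1,\dots,e_d$ of $\mathfrak t$, put $u_i=\Delta(T)(1-T\kappa_0)^{-1}e_i$. These are entire in $T$ with values in $\mathcal H_\gamma$. By Cramer's rule in $\mathcal H/\mathcal H^l$, each of their Laurent coefficients lies in $k[T]$ and is independent of $v$. Their Taylor expansions at $T=1$ thus lie in $\widehat N[[T-1]]$ and satisfy $(1-T\tau)u_i\in N'[[T-1]]$.

As above, $(1-T\kappa)u_i=\mathrm{pp}(u_i)$. Computing the determinant of $(1-T\kappa)(1-T\kappa_0)^{-1}$ on $\mathfrak t\otimes\mathbb C_v$ gives (c). ∎

**Corollary 3.2.** *If $N$ is convergent, then $\dim U=d$, and there is an exact sequence*
$$0\to\bigoplus_{w\in S}\Lambda_w(N)\to U\xrightarrow{\,1-\tau\,}N_{\mathcal K}/(1-\tau)N_{\mathcal K}.$$
*If $L_v(N)\ne0$, then $\Lambda_w(N)=0$ for all $w\ne v$. In particular $\Lambda_w(N)=0$ for all $w\ne\infty$.*

*Proof.* We have $\dim U=d$ because $L_\infty(N)\neq0$. Exactness follows from Lemma 2.1 and the remark after it. For $w\ne v$, the subspace $\Lambda_w(N)$ is killed by $\mathrm{reg}_v$. ∎

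## 4. Transcendence

**Theorem (Fernandes [Fe]).** *Let $g$ be a vector of power series in $y$, convergent near $0$ in $\mathbb C_v$, with coefficients in a finite extension of $K$. Suppose that $g(y^a)=M(y)g(y)$, where $a\ge2$ and $M$ is invertible over $k(y)$. Let $\beta\in k$ with $0<|\beta|_v<1$, and suppose that no $\beta^{a^i}$, $i\ge0$, is a pole of $M$ or $M^{-1}$. Then*
$$\operatorname{trdeg}_kk(g(\beta))=\operatorname{trdeg}_{k(y)}k(y)(g).$$

The theorem is stated there for the infinite place of a rational function field. Taking that field to be $\mathbb F_q(1/\pi_v)$ gives the form above.

**Lemma 4.1.** *Let $\mathcal N$ be a $\tau$-module with a basis, and let $f\in\widehat{\mathcal N}_v$ with $(1-\tau)f\in\mathcal N$. For all large $m$ and all $x\mid v$,*
$$\operatorname{trdeg}_kk(f(\xi_m))=\operatorname{trdeg}_{\mathcal K}\mathcal K(f^x).$$
*This number is the Krull dimension of $\mathcal K[f]$.*

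*Proof.* Put $y=\pi_v$ and $a=q^{\deg v}$. The $\mathcal K$-span of $1$ and the coordinates of $f^x$ is a finite-dimensional $k(y)$-subspace of $k((y))$. It is stable under $\sigma^{\deg v}$, which acts by $y\mapsto y^a$.

Choose a basis $g$ of this space consisting of power series. The substitution $y\mapsto y^a$ preserves linear independence over $k(y)$, as one sees by sorting exponents modulo $a$. So $g(y^a)=M(y)g(y)$ with $M$ invertible.

For large $m$ with $\xi_m\in D_x$, the point $y(\xi_m)$ satisfies Fernandes's hypothesis, and $k(g(\xi_m))=k(f(\xi_m))$. This gives the equality for such $m$. Its left side is independent of large $m$, and the $\xi_m$ visit every disc, so it holds for all $x$. Finally, $\operatorname{Spec}\mathcal K[f]$ is the union of the $\operatorname{Spec}\mathcal K[f^x]$. ∎

We say that a point $y$ over $k$ is a *specialization* of a point $\tilde y$ over $\mathbb C_v$ if every polynomial over $k$ that vanishes at $\tilde y$ also vanishes at $y$.

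**Proposition 4.2.** *Let $N$ be positive, and let $f\in\widehat N_v$ with $b=(1-\tau)f\in N'$. For large $m$ there is a specialization $y_m\in N|_{\xi_m}$ of $f(\xi_m)$ such that*
$$[b+\tau b+\dots+\tau^{m-1}b]+\jmath(y_m)\in\mathfrak m\mathfrak t.$$

*Proof.* **Step 1: fibres of the variety of relations.** Let $\mathcal A_x$ be the algebraic closure of $\mathcal K$ in $\mathcal K(f^x)$. It is a finite extension of $\mathcal K$ whose elements are meromorphic on $D_x$. Each $\xi_i\in D_x$ therefore defines a place of $\mathcal A_x/k$, and distinct $i$ give distinct places.

For $i\in\mathbb Z$ with $\xi_i\in D_x$, take coordinates in a local basis of $N$ at $\xi_i$. Consider the polynomials $\Theta\in\mathcal A_x[Y]$ that vanish at $f^x$ and whose coefficients are holomorphic at $\xi_i$. Let $Z_i\subset N|_{\xi_i}$ be the common zero set of the $\Theta(\xi_i;Y)\in k[Y]$. It does not depend on the local basis.

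Thus $Z_i$ is a fibre of the closure of $\operatorname{Spec}\mathcal A_x[f^x]$ over the curve with function field $\mathcal A_x$. The generic fibre is geometrically irreducible, since $\mathcal A_x$ is algebraically closed in its function field. By [EGA IV, 9.2.6, 9.7.7], for all but finitely many $i\in\mathbb Z$ the set $Z_i$ is nonempty and irreducible of dimension $\operatorname{trdeg}_{\mathcal K}\mathcal K(f^x)$.

Now $f(\xi_m)$ is a $\mathbb C_v$-point of $Z_m$. By Lemma 4.1, for large $m$ it is a generic point of $Z_m$. Also $Z_{-m}\ne\emptyset$ for large $m$.

**Step 2: transport through the singularity.** Choose a basis of $N$ over the semilocal ring at $\xi_{-m},\dots,\xi_m$, and write $\tau=B\sigma$. Then
$$\sigma f=\Phi f+c,\qquad\Phi=B^{-1},\quad c=-\Phi b.$$
At $\xi_i$ with $-m\le i<m$ and $i\ne0$, both $\Phi$ and $c$ are regular and $\Phi$ is invertible. At $\xi$, positivity gives $N_\xi\subset N'_\xi=B N_\xi$. So $\Phi$ and $c$ are regular at $\xi$ too.

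For $-m\le i<m$, the affine map $a_i(y)=\Phi(\xi_i)y+c(\xi_i)$ sends $Z_i$ into $Z_{i+1}$. To see this, note that $\sigma$ maps $\mathcal K(f^{\mathrm{Fr}x})$ into $\mathcal K(f^x)$, and hence $\mathcal A_{\mathrm{Fr}x}$ into $\mathcal A_x$. If $\Theta$ is one of the relations defining $Z_{i+1}$, then $\Theta^\sigma(\Phi Y+c)$ is one of those defining $Z_i$. Its value at $\xi_i$ is $\Theta(\xi_{i+1};a_i(Y))$.

Choose $y_{-m}\in Z_{-m}$ and put $y_{i+1}=a_i(y_i)$. Then $y_m\in Z_m$ is a specialization of $f(\xi_m)$.

**Step 3: the polar part.** Let $s_m$ be the constant vector $y_m$, and put $s_i=b+\tau s_{i+1}$ for $0\le i<m$. The class of $s_0$ in $\mathfrak t$ is the element in the statement. By descending induction, $s_i$ is regular at $\xi_i$ with value $y_i$ for $1\le i\le m$.

So $\Phi s_0=\sigma s_1-c$ is regular at $\xi$, with value $y_1-c(\xi)=\Phi(\xi)y_0$. Hence $\Phi(s_0-y_0)$ vanishes at $\xi$. That is, $s_0\in N_\xi+\mathfrak mN'_\xi$. ∎

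**Proof of Theorem 1.** Replacing $\tau$ by $c\tau$, we may take $c=1$. Suppose that $L_v(N)\in k^\times$. By Proposition 3.1, $U$ has a basis $f_1,\dots,f_d$, and $\det(\mathrm{reg}_vf_i)\in k^\times$.

By (3), this determinant is a polynomial over $k$ evaluated at $(f_{i,v}(\xi_m))_i$. As its value is algebraic, the polynomial takes the same nonzero value at every specialization.

Apply Proposition 4.2 to $N^{\oplus d}$ and $(f_{1,v},\dots,f_{d,v})$. It gives a specialization at which all $d$ columns lie in $\mathfrak m\mathfrak t$. Since $\mathfrak t\neq0$, this is a proper subspace of $\mathfrak t$. So the determinant vanishes there, a contradiction. ∎

## 5. Algebraic independence

### Galois groups

The $\tau$-modules form a Tannakian category over $k$. Since $k$ is algebraically closed, the subcategory generated by finitely many objects is equivalent to $\mathrm{Rep}_k(G)$ for an affine group scheme $G$ of finite type [De, Corollary 6.20]. We call $G$ their Galois group and write $\mathcal N\mapsto V(\mathcal N)$ for the equivalence.

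*The group $G$ is smooth.* Let $\mathcal R$ be the $\mathcal K$-algebra corresponding to $k[G]$; its spectrum is a $G$-torsor. It has no nonzero proper $\tau$-stable ideal, so it is reduced. Hence $\sigma^*\mathcal R\cong\mathcal R$ is reduced. Since $\sigma\mathcal K=\mathcal K^q$, this says that $\mathcal R\otimes_{\mathcal K}\mathcal K^{1/q}$ is reduced. So $\mathcal R$ is geometrically reduced, and $G$ is smooth. We identify $G$ with $G(k)$.

The functor $V$ commutes with the twist $(p)$, because the twist is the image of the symmetric tensors of order $p$ in $\mathrm{Sym}^p$.

For $b\in\mathcal N$, let $\mathcal N_b=\mathcal N\oplus\mathcal Ke$ with $\tau e=e+b$. Its Galois group $G_b$ acts faithfully by affine maps on the fibre $\mathbb A_b$ of $V(\mathcal N_b)\to k$ above $1$. The linear parts form the Galois group of $\mathcal N$. There is a fixed point if and only if $b\in(1-\tau)\mathcal N$.

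**Lemma 5.1.** *Let $\mathcal N=\mathcal N_0\oplus\mathcal N_1$, and let $f=(f_0,f_1)\in\widehat{\mathcal N}_v$ with $b=(1-\tau)f\in\mathcal N$. Suppose that $G_b$ contains all translations by $V(\mathcal N_1)$. Then, for large $m$, the coordinates of $f_1(\xi_m)$ are algebraically independent over $k(f_0(\xi_m))$.*

*Proof.* Let $\mathcal K[Y_0,Y_1]$ be the polynomial ring on the coordinates, with $\sigma$ extended by the equation $(1-\tau)Y=b$. It is the quotient of $\mathrm{Sym}(\mathcal N_b^\vee)$ obtained by setting the coordinate of $e$ equal to $1$. So it corresponds to $k[\mathbb A_b]$ under $V$.

The ideal of relations of $f$ is $\sigma$-stable and thus corresponds to a $G_b$-stable ideal. An ideal stable under all translations in a set of variables is generated by its elements that do not involve those variables. Transporting this back, $\mathcal K[f]$ is a polynomial ring over $\mathcal K[f_0]$ in the coordinates of $f_1$. Apply Lemma 4.1 to $f$ and to $f_0$. ∎

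**Lemma 5.2.** *Let $H$ be the Galois group of a direct sum of simple motives, and let $N$ be a convergent summand. The centre of $H$ acts on $V(N)$ through all nonzero scalars.*

*Proof.* The group $H^0$ is reductive, because $H$ has a faithful semisimple representation. The character $\chi=\det V(N)$ has infinite order, because no positive power of the convergent motive $\det N$ is trivial. So $\chi$ is nontrivial on the central torus of $H^0$.

Choose a cocharacter $\mu$ of that torus with $\langle\chi,\mu\rangle\ne0$. The sum of its conjugates under $H/H^0$ is central in $H$ and pairs nontrivially with $\chi$. By Schur's lemma it acts on $V(N)$ by nonconstant scalars. ∎

We will use the following fact twice.

$(\ast)$ Suppose that a group acts on an affine space, and that a central element has as its linear part a scalar other than $1$. Then that element has a unique fixed point, and the whole group fixes it.

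**Proposition 5.3.** *Let $N_1,\dots,N_s$ be pairwise inequivalent simple convergent motives. For each $i$, let $f_{i1},\dots,f_{ir_i}\in\widehat N_{i,v}$. Suppose that the $b_{ij}=(1-\tau)f_{ij}$ lie in $N_i'$ and, for each $i$, are $k$-linearly independent modulo $(1-\tau)N_{i,\mathcal K}$. Then for each $m\ge1$, the coordinates of all the $f_{ij}(\xi_m)$ are algebraically independent over $\mathcal P_v$.*

*Proof.* We may assume that all $r_i\geq1$, and by Lemma 2.2 that $m$ is large. Any finite set of generators of $\mathcal P_v$ lies in $k(f_0(\xi_m))$, for some direct sum $\mathcal N_0$ of simple motives and some $f_0\in\Lambda_v(\mathcal N_0)$.

Put $\mathcal N_1=\bigoplus N_i^{r_i}$, $b=(0,(b_{ij}))$ and $V_i=V(N_i)$. Let $H$ be the Galois group of $\mathcal N_0\oplus\mathcal N_1$. The translations in $G_b$ form a closed $H$-stable subgroup $W\subset V(\mathcal N_1)$, and $G_b/W=H$ on $k$-points. By Lemma 5.1 it suffices to prove that $W=V(\mathcal N_1)$.

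Suppose not. The quotient $V(\mathcal N_1)/W$ is a nontrivial connected unipotent group, so it maps onto $\mathbb G_a$. Thus the additive polynomials vanishing on $W$ form a nonzero $H$-submodule of
$$\bigoplus_{e\ge0}\bigoplus_i\big((V_i^*)^{(p^e)}\big)^{r_i}.$$
The representations $(V_i^*)^{(p^e)}$ are irreducible and pairwise non-isomorphic. For distinct $i$ this is the inequivalence hypothesis. For equal $i$ it holds because $\det V_i$ has infinite order.

So this submodule contains an irreducible submodule of a single summand $((V_i^*)^{(p^e)})^{r_i}$. Using Schur's lemma and taking $p^e$-th roots, we find $(c_j)\ne0$ in $k^{r_i}$ such that $\sum_jc_j\mathrm{pr}_{ij}:V(\mathcal N_1)\to V_i$ kills $W$.

Put $b'=\sum_jc_jb_{ij}$. Then $G_b$ acts on $\mathbb A_{b'}$ through $H$. By Lemma 5.2 and $(\ast)$ it has a fixed point. So $b'\in(1-\tau)N_{i,\mathcal K}$, contrary to hypothesis. ∎

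**Proof of Theorem 2.** Let $N$ be convergent with $L_v(N)\ne0$. Choose a basis $\omega_1,\dots,\omega_a$ of $\Lambda_v(N)$, and extend it by $f_1,\dots,f_r$ to a basis of $U$. By Corollary 3.2, the $(1-\tau)f_j$ are linearly independent modulo $(1-\tau)N_{\mathcal K}$.

By (3) and Proposition 3.1, there are $t_j\in\mathfrak t$ such that $L_v(N)$ is, up to $\sim$, the value at $Y_j=f_{j,v}(\xi_m)$ of
$$D_N(Y)=\det\big(\jmath\omega_1(\xi_m),\dots,\jmath\omega_a(\xi_m),\ t_1+\jmath Y_1,\dots,t_r+\jmath Y_r\big).$$
At that point the columns form a basis of $\mathfrak t\otimes\mathbb C_v$. In particular $a\le h(N)$.

If $a=h(N)$, the first $a$ columns span the image of $\jmath$. Then $D_N$ is constant, and
$$L_v(N)\sim\det\big(\jmath\omega_1(\xi_m),\dots,\jmath\omega_a(\xi_m)\big),\tag{5}$$
computed in a $k$-basis of $\operatorname{im}\jmath$. For simple $N$ this lies in $\mathcal P_v$.

If $a<h(N)$, choose $y$ with $\jmath y$ outside the span of the first $a$ columns. In the basis of columns, $\jmath y$ has a nonzero coefficient on some $\mathrm{reg}_vf_j$. Adding $y$ to $Y_j$ then changes the value of $D_N$. So $D_N$ is nonconstant.

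For the non-critical $N_i$, the $D_{N_i}$ are thus nonconstant polynomials over $\mathcal P_v$ in disjoint sets of variables. By Proposition 5.3 they are evaluated at numbers algebraically independent over $\mathcal P_v$. So their values are algebraically independent over $\mathcal P_v$. ∎

## 6. Finite places: proof of Theorem 3

By multiplicativity we may assume that $N$ is simple. Let $v\ne\infty$. By Corollary 3.2, $\Lambda_v(N)=0$.

**The vanishing criterion.** If $\Lambda_\infty(N)\ne0$, then $L_v(N)=0$ by Corollary 3.2.

If $\Lambda_\infty(N)=0$, then $U$ injects into $N_{\mathcal K}/(1-\tau)N_{\mathcal K}$. Let $f=(f_1,\dots,f_d)$ be a basis of $U$. By (3), there is a single polynomial $D$ over $k$ with $L_w(N)\sim D(f_w(\xi_m))$ for every $w\in S$. It is nonzero because $L_\infty(N)\ne0$. By Proposition 5.3 the coordinates of $f_v(\xi_m)$ are algebraically independent. Hence $L_v(N)\ne0$.

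**Independence of $v$.** Fix $j\ge1$. Let $J=R_k[T]/(T-1)^j$ with $\tau=T\sigma$, and put $\mathcal N=N^{\oplus d}\otimes J$. The vector $u=(u_1,\dots,u_d)$ of Proposition 3.1(c), taken modulo $(T-1)^j$, is a unit of $\mathcal N$.

By (3), the first $j$ Taylor coefficients of $\Delta^{d-1}L_v(N,T)$ at $T=1$ are polynomials in $u_v(\xi_m)$. These polynomials are defined over $k$ and do not depend on $v$. So it suffices to show that the ideal of relations of $u_v(\xi_m)$ over $k$ does not depend on $v\ne\infty$.

The Galois group of $J$ is finite, since $J$ is given by a constant matrix of finite order. By Lemma 5.2, the identity component of the Galois group of $N\oplus J$ contains all scalars on $V(N)$, and it acts trivially on $V(J)$. So the Galois group of $\mathcal N$ contains all nonzero scalars.

Put $b=(1-\tau_{\mathcal N})u$. The group $W$ of translations in $G_b$ is stable under the linear parts, hence under scalars. Thus $W=V(\mathcal W)$ for a $\tau$-submodule $\mathcal W\subset\mathcal N_{\mathcal K}$. By $(\ast)$, the group $G_b/W$ has a fixed point on $\mathbb A_b/W$. So there is $g\in\mathcal N_{\mathcal K}$ with
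$$b_0=b-(1-\tau)g\in\mathcal W.$$
Neither $g$ nor $\mathcal W$ depends on $v$.

The image of $u_v-g$ modulo $\mathcal W$ is $\tau$-invariant. It is zero, because all simple constituents of $\mathcal N$ are isomorphic to $N$ and $\Lambda_v(N)=0$. So $u_v-g\in\widehat{\mathcal W}_v$ solves $(1-\tau)y=b_0$.

The module $\mathcal W_{b_0}$ is the submodule of $\mathcal N_b$ spanned by $\mathcal W$ and $e+g$. Its Galois group therefore contains all translations by $W$. By Lemma 5.1, for large $m$ the point $u_v(\xi_m)$ is generic in the affine space $g(\xi_m)+\mathcal W|_{\xi_m}$. This space does not depend on $v$. ∎

## 7. Proofs of Theorems A–D

We enlarge $S$ as needed. The *Frobenius eigenvalues* of a motive at $\mathfrak p$ are the eigenvalues of $\tau^{\deg\mathfrak p}$ on its fibre at a point above $\mathfrak p$.

### The motives

**Artin motives.** Let $\rho$ factor through $\Gamma=\mathrm{Gal}(F/K)$, with $F/K$ unramified outside $S$. Let $V_\rho$ be its space over $k$. Put
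$$N_\rho=(\mathcal O_{F,S}\otimes_{\mathbb F_q}V_\rho^*)^\Gamma,\qquad\tau(a\otimes w)=a^q\otimes w;$$
compare [Ye, §4]. By Galois descent this is a motive of rank $\dim\rho$ with no singularity at $\xi$. Its Frobenius eigenvalues are those of $\rho(\mathrm{Frob}_{\mathfrak p})$.

**The Tate motive.** We use a variant of the shtuka function of Drinfeld and Thakur. Let $x_0\mid\infty$ be the point with $\xi\in D_{x_0}$. The map $\mathrm{Fr}^*-1$ is onto on $\mathrm{Pic}^0(X_k)$, being dual to the Lang isogeny. So there are a divisor $\mathfrak d$ of degree $0$ and $g\in\mathcal K^\times$ with
$$\operatorname{div}g=\mathrm{Fr}^*\mathfrak d-\mathfrak d-\xi+x_0.$$
Let $\mathsf C$ be the module of sections of $\mathcal O(\mathfrak d)$, with $\tau=g\sigma$. This is a rank one motive with a simple pole at $\xi$.

Replacing $(\mathfrak d,g)$ by $(\mathfrak d+\operatorname{div}s,\ g\,\sigma s/s)$ moves $\mathfrak d$ off any finite set. Take $\mathfrak d$ disjoint from the points above $\infty$, and scale $g$ so that
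$$(g/\pi)(x_0)\prod_{x\mid\infty,\ x\ne x_0}g(x)=-1.\tag{6}$$
Further moves that avoid these points preserve (6).

Let $\psi(\mathfrak p)$ be the Frobenius eigenvalue of $\mathsf C$, extended multiplicatively to ideals. It equals $\prod_{x\mid\mathfrak p}g(x)$ when $\mathfrak d$ avoids $\mathfrak p$. For $a\in K^\times$, move $\mathfrak d$ off $\operatorname{div}a$ and apply Weil reciprocity to $g$ and $a$. There are three contributions.

- The finite zeros and poles of $a$ contribute $\psi(aA)$.
- The divisor $\mathrm{Fr}^*\mathfrak d-\mathfrak d-\xi$ contributes $a(\xi)=a$, because $a(\mathrm{Fr}^*\mathfrak d)=a(\mathfrak d)$.
- By (6), the points above $\infty$ contribute $\operatorname{sgn}(a)^{-1}$.

Hence $\psi(aA)=[aA]^{-1}$. So $I\mapsto\psi(I)[I]$ is a character of the class group of $A$. By class field theory it is an unramified Artin character trivial on $G_\infty$. Twisting $\mathsf C$ by its inverse, we may assume that $\psi(I)=[I]^{-1}$. Then
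$$L(\rho,n)\sim L_\infty(N_\rho\otimes\mathsf C^{n}),\qquad L_v(\rho,n)\sim L_v(N_\rho\otimes\mathsf C^{n}).$$
For $n\ge1$ this motive is positive and convergent.

**Anderson modules.** Let $M$ be the Anderson motive of $E/F$. Form $(M\otimes_Ak)^\vee\otimes N_\rho\otimes\mathsf C^n$ over $\mathcal O_{F,S}\otimes k$, for $S$ large and $n\ge0$.

If $F/K$ is separable, restriction of scalars to $R_k$ gives a motive $N$ with the same L-series. If $F/K$ has inseparable degree $p^e$, then $F$ is separable over $K^{1/p^e}$, and we restrict to that field instead. The motive $N$ is positive, because $\sigma^*M\to M$ is regular with nonzero cokernel.

It is also convergent. At a good prime $\mathfrak P$, the reduction of $M$ is finitely generated over $\mathbb F_q[\tau^{\deg\mathfrak P}]$. So a nonconstant element of $A$ is integral over $\mathbb F_q[\beta]$, for each Frobenius eigenvalue $\beta$ of $M$. This forces $|\beta|_\infty>1$.

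The Euler product converges uniformly on $|T|_\infty\le1$ (see [CGL, §1]). Hence $L_\infty(N)\sim L(E^\vee,\rho,n)$.

**Proof of Theorems A and D(1).** Since $L_\infty(N)\ne0$, Theorem A follows from Theorem 1. Theorem D(1) follows from Theorem 3, with $S$ containing any two given finite places. ∎

### Periods at infinity

Let $F_w/K_\infty$ be a large finite Galois extension. The ring
$$F_w\otimes_{K_\infty}\widehat{\mathcal K}_\infty=(\mathbb F_w\otimes k)((\pi_w))$$
has $\sigma$-invariants $k$. Suppose that $N$ has a $\tau$-invariant basis over this ring. Then its invariants form a representation $\mathbb V(N)$ of $G_\infty$, and $\Lambda_\infty(N)=\mathbb V(N)^{G_\infty}$. This construction commutes with tensor products. It applies in three cases.

- $\mathbb V(N_\rho)=\rho^*$, by definition.
- $\mathbb V(\mathsf C)=\varepsilon$. Put $\delta=\deg\infty$. By (6), at $x_0$ we have $\tau^\delta=-\pi s\,\sigma^\delta$ with $s\in1+\pi k[[\pi]]$. The element $\eta\prod_{i\ge0}\sigma^{\delta i}s$ is fixed by $\tau^\delta$. It determines a $\tau$-invariant basis, on which $G_\infty$ acts by $\varepsilon$.
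- For a Drinfeld $\mathbb F_q[\theta]$-module $\varphi$ with dual motive $N_\varphi$, we have $\mathbb V(N_\varphi)=\Lambda_\varphi\otimes_Ak$. This is Anderson's rigid analytic trivialization [An, §2]. It is given by the generating functions of the periods, which lie in the Tate algebra $F_w\langle t\rangle=\mathbb F_w[t]((\pi_w))$.

Therefore
$$\Lambda_\infty(N_\rho\otimes\mathsf C^n)=\mathrm{Hom}_{G_\infty}(\rho,\varepsilon^n),\qquad\Lambda_\infty(N_\varphi\otimes N_\rho\otimes\mathsf C^n)=\mathrm{Hom}_{G_\infty}(\rho,\Lambda_\varphi\otimes\varepsilon^n),\tag{7}$$
with coefficients in $k$.

For $n\ge1$, (2) shows that $h$ equals the rank for both kinds of motive. So $N_\rho\otimes\mathsf C^n$ is critical at $\infty$ exactly when $(\rho,n)$ is critical.

If $N_\varphi\otimes N_\rho\otimes\mathsf C^n$ were critical with $n\ge1$, then $G_\infty$ would act on $\Lambda_\varphi$ by scalars. All ratios of periods would then lie in $K_\infty$. This is impossible for a discrete lattice of rank at least $2$.

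For $n=0$, (2) gives $h(N_\varphi\otimes N_\rho)=\dim\rho$. So the condition in Theorem C says that this motive is not critical.

### Simplicity and inequivalence

Finitely many $\tau$-modules and morphisms can be defined with coefficients in a finite extension $K'$ of $K$. For almost every prime $\lambda$ of $K'$ they have $\lambda$-adic realizations, compatible with ranks, subobjects and tensor products. The realizations of $N_\rho$ and $N_\varphi\otimes N_\rho$ are $\rho^*$ and $V_\lambda(\varphi)\otimes\rho^*$.

We use Taguchi's theorem that $V_\lambda(\varphi)$ is semisimple, and the Tate conjecture for homomorphisms of Drinfeld modules, proved by Taguchi and Tamagawa; see [Tg]. For the $\varphi$ in Theorem C, they show that the $V_\lambda(\varphi)$ are absolutely irreducible and pairwise non-isomorphic on every open subgroup of $G_K$.

So for irreducible $\rho$, the representation $V_\lambda(\varphi)\otimes\rho^*$ is absolutely irreducible. It determines $\varphi$, and it determines
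$$\rho^*=\mathrm{Hom}_{G_F}(V_\lambda(\varphi),V_\lambda(\varphi)\otimes\rho^*)$$
for any sufficiently large finite Galois $F/K$. Hence the motives $N_\rho$ and $N_\varphi\otimes N_\rho$ are simple and pairwise non-isomorphic. The same holds after tensoring with a fixed $\mathsf C^n$.

Now consider the pole orders of the elementary divisors of $\tau$ at $\xi$. They form the set $\{n\}$ for $N_\rho\otimes\mathsf C^n$, and $\{n,n+1\}$ for $N_\varphi\otimes N_\rho\otimes\mathsf C^n$. The twist $(p)$ multiplies them by $p$. Since $p\nmid n$ in the first family, all the motives in Theorems B(2) and C are pairwise inequivalent.

### Conclusion

**Proof of Theorem B(1).** Put $r=\dim\rho$. Formula (5) does not require simplicity, and here $\jmath$ is injective. So $L(\rho,n)\sim\omega(\xi_m)$, where $\omega=\omega_1\wedge\dots\wedge\omega_r$ spans $\Lambda_\infty(N_{\det\rho}\otimes\mathsf C^{nr})$. Likewise $\zeta_A(Q-1)\sim\omega_0(\xi_m)$, where $\omega_0$ spans $\Lambda_\infty(\mathsf C^{Q-1})$.

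Choose $j\ge1$ with $(\det\rho)^j=1$. Then $\omega^{j(Q-1)}$ and $\omega_0^{nrj}$ both span the line $\Lambda_\infty(\mathsf C^{nrj(Q-1)})$. Hence $L(\rho,n)\sim\varpi^{nr}$. ∎

**Proof of Theorems B(2) and C.** By Theorem 2, the listed L-values are algebraically independent over $\mathcal P_\infty$. The number $\varpi$ is algebraic over $\mathcal P_\infty$ by (5), and it is transcendental over $k$ by Theorem 1. ∎

**Proof of Theorem D(2).** The non-vanishing criterion is Theorem 3 combined with (7). At a finite place $v$ we have $\Lambda_v=0$ and $h>0$, so none of these motives is critical at $v$. Theorem 2 gives the algebraic independence. ∎
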